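\documentclass{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Dig}{\mathcal{D}}
\newcommand{\Per}{{\bf P}}
\newcommand{\en}{{\bf e}}
\newcommand{\Mn}{{\bf M}}
\newcommand{\Ann}{\mathfrak{a}}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The stable relation of a tiling solenoid]{The stable relation of a tiling solenoid: the Pisot conjecture in higher dimensions}
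\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anderson and Putnam have shown that the hull of an aperiodic self-affine tiling is a Smale space with totally disconnected stable sets. We identify its stable equivalence relation, up to a null set, when the expansion is of Pisot type and the substitution matrix has irreducible characteristic polynomial. It follows that the Pisot conjecture holds in every dimension: such a tiling of $\R^n$ with at least two prototiles has pure discrete spectrum. The tiles may be fractal or disconnected, and the expansion need not be unimodular. Two planar examples show that the conclusion can fail for a single prototile, and for Pisot eigenvalues that are not conjugate. The $aab/ab$-solenoid is used to illustrate the constructions.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{AP} Anderson and Putnam showed that an aperiodic substitution makes its tiling space into a Smale space with totally disconnected stable sets. Tiling spaces are therefore Wieler solenoids \cite{Wie}, and in dimension one they are among the solenoids of Williams \cite{Wil}. Deeley and Yashinski \cite{DY}, extending work of Gon\c{c}alves \cite{Gon} on tilings, wrote the stable groupoid of a Wieler solenoid as an increasing union of open subgroupoids $G_0\subset G_1\subset\cdots$. Roughly, $G_j$ records the pairs of points that are brought together by $j$ steps of the dynamics. This leaves open which pairs are ever brought together. For tilings, that question decides whether the tiling is a pure point diffractive quasicrystal. We answer it for tilings of $\R^n$ that satisfy two algebraic conditions.

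We first describe the setting; Section \ref{SecTilings} has the precise definitions. A self-affine tiling $\T$ of $\R^n$ is made of translates of $m$ prototiles. It comes with an expanding linear map $Q$, and with an $m\times m$ matrix $M$ that counts the tiles in each expanded prototile. We say that $Q$ is of \emph{Pisot type} if it is diagonalizable over $\C$, its eigenvalues are algebraic conjugates of equal multiplicity, and their remaining conjugates have modulus less than one. This is the setting of Lee and Solomyak \cite{LS}, who showed that translation on the tiling space then has a relatively dense set of eigenvalues. Our main result gives a condition under which the eigenfunctions span.

\begin{theorem}[see Theorem \ref{MainThm}] \label{IntroMain}
Let $\T$ be a self-affine tiling of $\R^n$ with at least two prototiles. Suppose that its expansion is of Pisot type and that the characteristic polynomial of its substitution matrix is irreducible over $\QQ$. Then $\T$ has pure discrete spectrum.
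\end{theorem}

Nothing is assumed about the shapes of the tiles or about how the substitution arranges them. By \cite{LMS1}, the control points of such a tiling have pure point diffraction. By \cite{BKe}, the map from its tiling space onto the maximal equicontinuous factor is almost everywhere one-to-one.

The proof also determines the stable groupoid $G^s(\Per)$ of Putnam and Spielberg \cite{PS}, for $\Per=\{\T\}$. Let $\Xi_\infty$ be the smallest subgroup of $\R^n$ that contains the return vectors of $\T$ and is invariant under $Q^{-1}$, with the discrete topology.

\begin{theorem}[see Theorem \ref{GroupoidThm}]
Under the same hypotheses, $G^s(\Per)$ is an open subgroupoid of full measure in $\R^n\rtimes\Xi_\infty$. The stable algebra is a subalgebra of $C_0(\R^n)\rtimes\Xi_\infty$ and is weakly dense in $L^\infty(\R^n)\rtimes\Xi_\infty$.
\end{theorem}

When $n=1$ and the tiles are intervals, Theorem \ref{IntroMain} is the statement of the Pisot substitution conjecture, which is surveyed in \cite{ABBLS}. The published cases include two letters, due to Barge and Diamond \cite{BD} and Hollander and Solomyak \cite{HS}, and $\beta$-substitutions, due to Barge \cite{Bar}. Our concern is with arbitrary $n$. There one has criteria and algorithms that can be run on a given substitution \cite{AL, BSW, LMS2, Sol1}. For a single prototile one has the lattice tiling theorem of Lagarias and Wang \cite{LW}. For $n\ge2$ and $m\ge2$ we know of no earlier result that deduces pure discrete spectrum from $Q$ and $M$ alone.

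Higher dimensions bring two new difficulties. First, the literal extension of the conjecture is false. In Section \ref{SecCounter} we construct a planar tiling with two prototiles, irreducible characteristic polynomial and expansion $\operatorname{diag}(1+\sqrt2,3)$, whose spectrum is not pure discrete. There is a similar tiling with one prototile and expansion $3$. So neither the conjugacy of the eigenvalues nor the assumption $m\ge2$ can be dropped. Second, fractal tiles satisfy no visible relations. On the line the words $ab$ and $ba$ cover the same interval, and nothing of this kind is given in general.

We obtain such relations by algebra. Let $\ZZ$ consist of the finite linear combinations of tiles whose indicator functions cancel. Let $\K\subseteq\ZZ$ consist of those that cancel tile by tile, at almost every point, after enough substitutions. Both are modules over the group ring of a group of translations, of some rank $D$. Applying Galois automorphisms to the moments of the tiles gives $\rank\ZZ\le m(1-n/D)$. Applying them to the moments of the internal coordinates of a suitable multiple tiling gives $\rank\K\ge m(1-n/D)$. It follows that $\K=\ZZ$. We then show that a nonzero polynomial multiple of $\T$ is a locally finite sum of elements of $\ZZ$. Hence the stable classes of the translates of $\T$ satisfy a polynomial equation, and this forces them to be periodic.

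The last step needs all powers of $Q$ to have simple eigenvalues. For $m\ge2$ we prove that this follows from the other hypotheses (Theorem \ref{SimpleThm}). That result also marks the limits of Theorem \ref{IntroMain}. If $n\ge2$ and $Q$ is multiplication by an irrational Pisot number, as for the Penrose tiling, then the characteristic polynomial is never irreducible.

Several ideas are borrowed. The multiple tiling is a version of the one behind the coincidence rank of Barge and Kwapisz \cite{BKw} and Barge and Kellendonk \cite{BKe}. Transforms in the internal coordinates, and the matrix $\Mn$ of Section \ref{SecExpansion}, are familiar from diffraction theory \cite{BG}. The passage from a polynomial equation to periodicity uses a dilation argument of Kari and Szabados \cite{KS}. The final criterion for pure discrete spectrum is due to Solomyak \cite{Sol1}.

The paper is arranged in eight sections. Section \ref{SecTilings} reviews self-affine tilings and gives examples. Section \ref{SecStable} describes the stable relation in terms of tiles and constructs the multiple tiling. Sections \ref{SecModules}, \ref{SecPatterns} and \ref{SecGalois} introduce $\ZZ$ and $\K$, produce elements of them, and prove that they are equal. Section \ref{SecExpansion} treats the eigenvalues of $Q$. The main results are proved in Section \ref{SecMain}, and the counterexamples are in Section \ref{SecCounter}.

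\section{Self-affine tilings} \label{SecTilings}

\begin{definition}
A \emph{substitution} consists of labelled compact sets $T_1,\dots,T_m\subset\R^n$, each the closure of its interior, a linear map $Q$ whose eigenvalues have modulus greater than one, and finite sets $\Dig_{ij}\subset\R^n$ such that
\[
QT_j=\bigcup_{i=1}^m\ \bigcup_{y\in\Dig_{ij}}(T_i+y),
\]
where the sets on the right have disjoint interiors. A \emph{tile} is a labelled translate of one of the \emph{prototiles} $T_i$. We put
\[
\omega(T_j+v)=\{T_i+Qv+y \mid 1\le i\le m,\ y\in\Dig_{ij}\},\qquad M=(\#\Dig_{ij}),
\]
and we always assume that $M$ is primitive. A \emph{self-affine tiling} is a repetitive tiling $\T$ of $\R^n$, of finite local complexity, with $\omega(\T)=\T$.
\end{definition}

Translation on the hull $\Omega$ of $\T$ is uniquely ergodic \cite{Sol1}. We say that $\T$ has \emph{pure discrete spectrum} if the eigenfunctions of this action span $L^2(\Omega)$.

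Tile boundaries have Lebesgue measure zero \cite{Pra}. So the volumes of the prototiles form an eigenvector of the transpose of $M$, and the Perron--Frobenius eigenvalue is $\lambda=|\det Q|$. We write $\delta$ for the degree of $\lambda$ over $\QQ$. The characteristic polynomial of $M$ is irreducible exactly when $\delta=m$. Since $\lambda$ exceeds the moduli of its other conjugates, $\delta$ does not change when $\omega$ is replaced by a power.

A vector $v$ is a \emph{return vector} if $\T$ and $\T+v$ have a tile in common. We write $\dens(v)$ for the density of the union of their common tiles. The following criteria are \cite[Theorem 6.1]{Sol1} and \cite[Theorem 4.7]{LMS2}.

\begin{theorem} \label{Criterion}
Let $\T$ be a self-affine tiling.
\begin{enumerate}
\item If $\sum_{j}(1-\dens(Q^jv))<\infty$ for every $v$ in some basis of $\R^n$, then $\T$ has pure discrete spectrum.
\item If the return vectors form a Meyer set and $\T$ has pure discrete spectrum, then $\dens(Q^jv)\to1$ for every return vector $v$.
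\end{enumerate}
\end{theorem}

\subsection{Examples of self-affine tilings}

\begin{example}[$aab/ab$-solenoid]
Let $\tau$ be the golden mean, $T_a=[0,\tau]$, $T_b=[0,1]$ and $Q=\tau^2$. The rule $a\mapsto aab$, $b\mapsto ab$ is a substitution, and it fixes the tiling grown from the seed $b.a$. The characteristic polynomial is $X^2-3X+1$. The hull is the running example of \cite{DY}.
\end{example}

\begin{example}[Planar tilings]
Multiplication by an algebraic integer $\alpha$ on $\C=\R^2$ is of Pisot type when the conjugates of $\alpha$ other than $\alpha$ and $\bar\alpha$ lie in the open unit disc. The aperiodic tiling by the three pieces of the Rauzy fractal is an example. There $\alpha$ is a non-real root of $X^3+X^2+X-1$, and $M$ has characteristic polynomial $X^3-X^2-X-1$. The dual substitutions of \cite{AI} give similar tilings of $\R^n$ with $n+1$ prototiles. For constructions of planar tilings with a prescribed expansion, see \cite{Ken2}.
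\end{example}

\subsection{Internal coordinates}

From here until the end of Section \ref{SecMain}, $\T$ is a self-affine tiling whose expansion is of Pisot type.

We position the prototiles so that their control points, in the sense of \cite{Pra, LS}, are at the origin. Then the set $\mathcal{C}=\{v \mid T_i+v\in\T \text{ for some } i\}$ satisfies $Q\mathcal{C}\subseteq\mathcal{C}$. Let $\Gamma\subset\R^n$ be the group generated by $\mathcal{C}$. It is finitely generated by finite local complexity, it contains each $\Dig_{ij}$, and $Q\Gamma\subseteq\Gamma$. We need the following result, which is \cite[Theorem 4.1]{LS}.

\begin{theorem} \label{Rigidity}
If the eigenvalues of $Q$ have common multiplicity $k$, then $\mathcal{C}$ lies in a $\Z[Q]$-submodule of $\R^n$ with $k$ generators.
\end{theorem}

Let $D$ be the rank of $\Gamma$, and regard $\Gamma$ also as a lattice in $V=\Gamma\otimes\R$. The restriction of $Q$ to $\Gamma$ extends to a linear map $A$ of $V$. The inclusion $\Gamma\subset\R^n$ extends to a linear surjection $h:V\to\R^n$ with $hA=Qh$.

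\begin{lemma} \label{Normalize}
After $\omega$ is replaced by a power, the following hold.
\begin{enumerate}
\item The minimal polynomials over $\QQ$ of all the $A^j$, $j\ge1$, are irreducible and have the same degree $d$. Moreover $D=kd$, where $k$ is the multiplicity of each eigenvalue of $Q$.
\item The space $E^s=\ker h$ has an $A$-invariant complement $E^u$, and it has a norm in which $A|_{E^s}$ has norm at most some $\kappa<1$.
\item If $\delta\ge2$, then $D>n$.
\item If $D>n$, then $d\ge2$, the group $N\Gamma$ is dense in $\R^n$ for every $N\ge1$, and $\T$ has no nonzero period.
\end{enumerate}
\end{lemma}

\begin{proof}
The minimal polynomial over $\QQ$ of the eigenvalues of $Q$ annihilates $Q$, and hence $A$. So all its roots have the same multiplicity as eigenvalues of $A$. That multiplicity is at most $k$ by Theorem \ref{Rigidity}, and at least $k$ since $h$ is onto. The eigenvalues of $A$ on $\ker h$ are therefore the roots that are not eigenvalues of $Q$. These have modulus less than one, which gives (2). For (1), fix a root $\beta$ and pass to a power $j$ for which the degree of $\beta^j$ is least. If $D=n$, then $\lambda=|\det A|$ is an integer, which gives (3).

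Suppose $D>n$. There are roots on both sides of the unit circle, so $d\ge2$. Every root is an eigenvalue on every nonzero rational invariant subspace of $V$ or of its dual. The linear forms on $\R^n$ that are rational on $\Gamma$ give a rational invariant subspace of the dual on which all eigenvalues are expanding. So there are no such forms except zero, and $N\Gamma$ is dense. The periods of $\T$ form a $Q$-invariant subgroup of $\Gamma$ that is discrete in $\R^n$. They span a rational invariant subspace of $V$ on which $h$ is injective, so this subspace is zero as well.
\end{proof}

We fix such a power. The \emph{internal coordinate} $v^*$ of $v\in\Gamma$ is its projection to $E^s$ along $E^u$. Since $\Gamma$ is a lattice in $V$, we have the following finiteness property.
\begin{itemize}
\item[(F)] For each bounded set $B\subseteq E^s$, the number of $v\in\Gamma$ that lie in a given unit ball of $\R^n$ and have $v^*\in B$ is bounded independently of the ball.
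\end{itemize}

Let $\E$ be the set of all tiles $e=T_i+v$ with $v\in\Gamma$, and put $e^*=v^*$. A subset of $\E$ is \emph{internally bounded} if $e^*$ is bounded on it. Summing a geometric series gives a constant $C$ such that
\begin{equation} \label{Contract}
\|e'^*-A^je^*\|\le C\qquad\text{whenever } e'\in\omega^j(e).
\end{equation}
For all large $j$, a given tile of $\T$ lies in $\omega^j(e)$ for one of the finitely many $e\in\T$ that meet the unit ball. Hence $\T$ is internally bounded.

\section{The stable relation} \label{SecStable}

Suppose for the moment that $\T$ has no nonzero period. Then $\omega$ is a homeomorphism of $\Omega$ \cite{Sol2}, and $(\Omega,\omega)$ is a Smale space \cite{AP}. For $\Per=\{\T\}$, the map $t\mapsto\T-t$ identifies $\R^n$ with the unstable set of $\Per$. The stable groupoid is
\[
G^s(\Per)=\{(t,t') \mid \T-Q^jt \text{ and } \T-Q^jt' \text{ agree near } 0 \text{ for some } j\ge0\}.
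\]
Its topology has a base consisting of graphs of translations on small balls. We will work with a version of this relation on $\E$, which makes sense whether or not $\T$ has periods.

For $t\in\R^n$, let $\E_t$ be the set of tiles in $\E$ that contain $t$. Call $t$ \emph{generic} if no point $Q^jt$, $j\ge0$, lies on the boundary of a tile in $\E$. The generic points have full measure, and they are preserved by $Q$ and by translations in $\Gamma$. If $t$ is generic and $e\in\E_t$, then exactly one tile of $\omega^j(e)$ contains $Q^jt$. We call it $\omega^j_t(e)$.

\begin{definition}
Let $t$ be generic. Two tiles $e,e'\in\E_t$ are \emph{equivalent at $t$} if $\omega_t^j(e)=\omega_t^j(e')$ for some $j\ge0$. We write $[e]_t$ for the class of $e$. For $v\in\Gamma$, we write $[\T+v]_t$ for the class of the tile of $\T+v$ that contains $t$.
\end{definition}

Translation by $v\in\Gamma$ maps the classes at $t$ bijectively to the classes at $t+v$, and $\omega_t$ maps the classes at $t$ injectively to the classes at $Qt$. When $\T$ has no nonzero period and $t$ is generic,
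\begin{equation} \label{StableIs}
(t,t-v)\in G^s(\Per)\quad\text{if and only if}\quad[\T]_t=[\T+v]_t .
\end{equation}

\begin{lemma}
The number of classes at $t$ is bounded. If $D>n$, it is equal almost everywhere to a constant $r$.
\end{lemma}

\begin{proof}
By \eqref{Contract}, for large $j$ the map $\omega^j_t$ sends a given finite subset of $\E_t$ into the set of $e\in\E_{Q^jt}$ with $\|e^*\|\le C+1$. The size of this set is bounded by (F). The number of classes is a measurable $\Gamma$-invariant function of $t$, and a dense group of translations is ergodic.
\end{proof}

An \emph{overlap} is a tuple $\en=(e_1,\dots,e_l)$ of tiles in $\E$ whose interiors have nonempty intersection $O(\en)$. Its \emph{width} is $\max_{a,b}\|e_a^*-e_b^*\|$. By (F), there are only finitely many overlaps of given length and bounded width, up to translation by $\Gamma$.

A \emph{descendant} of $\en$ of level $j$ is an overlap $\en'$ with $e_a'\in\omega^j(e_a)$ for all $a$. The sets $Q^{-j}O(\en')$ partition $O(\en)$ up to a null set. As $j$ grows, these partitions refine one another and their mesh tends to zero. By \eqref{Contract}, all descendants of $\en$ of high enough level have width at most $2C+1$.

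\begin{definition}
A nonempty set $U\subseteq\E$ is \emph{admissible} if it is internally bounded and is a disjoint union of finitely many tilings of $\R^n$, each of which can be partitioned into translates of the patches $\omega^j(T_i)$ for arbitrarily large $j$.
\end{definition}

The tiling $\T$ is admissible. We need one more admissible set.

\begin{proposition} \label{Transversal}
If $D>n$, there is an admissible set $U_*$ such that, for almost every $t$, the set $U_*\cap\E_t$ contains exactly one tile from each class at $t$.
\end{proposition}

\begin{proof}
For an overlap $\en$ of length $r$, let $\gamma(\en)$ be the proportion of $O(\en)$ occupied by the points at which its tiles are pairwise inequivalent. There are countably many overlaps, so $\gamma(\en)>0$ for one of them. If $\en'$ is a descendant of level $j$, then $\gamma(\en')$ is the proportion of such points in $Q^{-j}O(\en')$. By the martingale convergence theorem, there are descendants of arbitrarily high level with $\gamma$ arbitrarily close to $1$. But $\gamma$ takes only finitely many values on overlaps of width at most $2C+1$. Hence some overlap of width at most $2C+1$ has $\gamma=1$. Call such overlaps \emph{full}.

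If $\en$ is full and $j$ is large, then all its descendants of level $j$ are full. One of them has all its tiles inside $Q^jO(\en)$, since that set contains a large ball. We repeat this step and use the finiteness of the set of full overlaps up to translation. The result is a full overlap $\en$, an integer $N\ge1$ and $y\in\Gamma$ such that $\en+y$ is a descendant of $\en$ of level $N$ whose tiles lie in $Q^NO(\en)$.

Put $\tilde\omega(e)=\omega^N(e)-y$ and $F(t)=Q^Nt-y$. Then $e_a\in\tilde\omega(e_a)$ for each $a$, and the closure of $O(\en)$ lies in $F(O(\en))$. So the fixed point of $F$ is in $O(\en)$, and the sets $F^j(O(\en))$ increase to $\R^n$. It follows that
\[
\T_a=\bigcup_{j\ge0}\tilde\omega^j(e_a),\qquad a=1,\dots,r,
\]
are tilings of $\R^n$ fixed by $\tilde\omega$. They are internally bounded, since $\tilde\omega$ contracts internal coordinates up to a bounded error. At a generic point of $F^j(O(\en))$, their tiles form a $\Gamma$-translate of a descendant of $\en$. These $r$ tiles are therefore pairwise inequivalent almost everywhere. We take $U_*=\T_1\cup\dots\cup\T_r$.
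\end{proof}

\section{The modules $\ZZ$ and $\K$} \label{SecModules}

Let $R=\QQ[\Gamma]$, with basis $x^v$, $v\in\Gamma$. It is a ring of Laurent polynomials in $D$ variables. For $a=\sum a_vx^v$ we put
\[
\bar a=\sum a_vx^{-v},\qquad a^A=\sum a_vx^{Av}.
\]
The \emph{rank} of a module over a domain is its dimension after extension to the field of fractions.

A \emph{chain} is a function $c:\E\to\QQ$ with internally bounded support. The ring $R$ acts on chains by $(x^vc)(e)=c(e-v)$. We identify an admissible set with its indicator function. The finitely supported chains form the free module $R^m$, with the prototiles as a basis. For a chain $c$ and a generic point $t$, let
\[
q_t(c)=\sum_{e\in\E_t}c(e)\,[e]_t .
\]
The sum is finite by (F). It lies in the rational vector space that has the classes at $t$ as a basis.

\begin{definition}
We define submodules $\K\subseteq\ZZ\subseteq R^m$ by
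\begin{align*}
\ZZ&=\Big\{c\in R^m \ \Big|\ \sum_{e\in\E_t}c(e)=0\text{ for almost every }t\Big\},\\
\K&=\{c\in R^m \mid q_t(c)=0\text{ for almost every }t\}.
\end{align*}
\end{definition}

\begin{example}
For the $aab/ab$-solenoid, $\Gamma=\Z[\tau]$. The difference of the patches $ab$ and $ba$ is the element
\[
z=T_a+x^{\tau}T_b-T_b-x^{1}T_a
\]
of $\ZZ$. The substituted words are $a\cdot ab\cdot ab$ and $a\cdot ba\cdot ab$, so substitution takes $z$ to a translate of itself. After $j$ steps, the two patches therefore differ on a proportion $\tau^{-2j}$ of their support. Hence $z\in\K$.
\end{example}

\begin{lemma} \label{TorsionFree}
The module $R^m/\K$ is torsion-free.
\end{lemma}

\begin{proof}
Let $c\in R^m\setminus\K$ and $0\ne p\in R$. The set $S=\{t \mid q_t(c)\neq0\}$ is bounded and has positive measure. Choose a linear form $\ell$ on $\R^n$, a point $v_0$ in the support of $p$, and $\epsilon>0$ such that $\ell(v_0)>\ell(v)+\epsilon$ for all other $v$ in that support. Let $b$ be the essential supremum of $\ell$ on $S$.

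For almost every $t\in S$ with $\ell(t)>b-\epsilon$, none of the points $t+v_0-v$ with $v\ne v_0$ lies in $S$. For such $t$, the vector $q_{t+v_0}(pc)$ is $p_{v_0}$ times a translate of $q_t(c)$, and so it is nonzero. These points have positive measure. Thus $pc\notin\K$.
\end{proof}

\section{Local patterns and finite chains} \label{SecPatterns}

In this section we produce finite chains from an infinite tiling. Fix an admissible set $U$. For $e\in\E$, let $f_e:\Gamma\to\QQ$ be the indicator function of $\{u \mid e\in U+u\}$, and put $f_i=f_{T_i}$. We let $R$ act on functions on $\Gamma$ by $(x^vf)(u)=f(u-v)$. Then $x^vf_e=f_{e+v}$.

Let $\mathcal{N}(e)$ be the set of tiles $e'$ that are at distance at most $1$ from $e$ and satisfy $f_ef_{e'}\ne0$. This set is finite by (F), because $U$ is internally bounded.

\begin{definition}
Let $W_e$ be the span of the functions $f_e\prod_{e'\in S}f_{e'}$, where $S\subseteq\mathcal{N}(e)$. The \emph{pattern module} of $U$ is $W=\sum_{e\in\E}W_e$.
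\end{definition}

Thus $W_e$ consists of the functions of $u$ that vanish unless $e\in U+u$, and that depend only on the tiles of $U+u$ within distance $1$ of $e$. It is finite-dimensional, and $W_{e+v}=x^vW_e$. So $W$ is a finitely generated $R$-module. Each $f\in W$ is bounded, and $u^*$ is bounded on its support.

To an $R$-linear map $\theta:W\to R$ we attach the finite chain
\begin{equation} \label{ctheta}
c_\theta=\big(\overline{\theta(f_1)},\dots,\overline{\theta(f_m)}\big)\in R^m .
\end{equation}
Equivalently, $c_\theta(e)$ is the coefficient of $x^0$ in $\theta(f_e)$.

\begin{lemma} \label{Slices}
For every $t$, the restriction of $c_\theta$ to $\E_t$ is a finite linear combination of the indicator functions of the sets $(U+u)\cap\E_t$, $u\in\Gamma$, with coefficients whose sum is zero. In particular, $c_\theta\in\ZZ$ if $U=\T$, and $c_\theta\in\K$ if $U=U_*$.
\end{lemma}

\begin{proof}
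Let $w(f)$ be the coefficient of $x^0$ in $\theta(f)$. The functional $w$ vanishes on $W_e$ for all $e$ outside a finite set $\mathcal{F}$.

For a nonempty finite set $P\subseteq\E_t$, let $f_{t,P}$ be the indicator function of
\[
\{u \mid (U+u)\cap\E_t=P\}.
\]
It lies in $W_e$ for each $e\in P$. If $|t-t'|\le1$, then $f_{t,P}f_{t',P'}$ lies in $W_e$ for each $e\in P\cup P'$. Each $U+u$ covers $\R^n$, so $f_{t,P}=\sum_{P'}f_{t,P}f_{t',P'}$, and this sum has finitely many nonzero terms. Hence
\[
\sum_Pw(f_{t,P})=\sum_{P,P'}w(f_{t,P}f_{t',P'})=\sum_{P'}w(f_{t',P'}),
\]
where only subsets of $\mathcal{F}$ contribute. The left side is therefore independent of $t$. It vanishes when $t$ lies in no tile of $\mathcal{F}$, so it vanishes for every $t$.

For $e\in\E_t$ we have $f_e=\sum_{P\ni e}f_{t,P}$. So the restriction of $c_\theta$ to $\E_t$ is $\sum_Pw(f_{t,P})1_P$, which proves the first statement. For almost every $t$, each set $(\T+u)\cap\E_t$ has one element, and each set $(U_*+u)\cap\E_t$ has one element in every class. This proves the second.
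\end{proof}

Up to a polynomial factor, these finite chains recover $U$.

\begin{lemma} \label{Decompose}
There are a nonzero $p\in R$, maps $\theta_1,\dots,\theta_l\in\Hom_R(W,R)$ and functions $g_1,\dots,g_l\in W$ such that
\[
\bar p\,U=\sum_{a=1}^l\sum_{v\in\Gamma}g_a(-v)\,x^vc_{\theta_a}.
\]
For each $t$, only finitely many terms are nonzero on $\E_t$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_l$ be a maximal $R$-independent family in $W$. The quotient of $W$ by their span is a finitely generated torsion module, so some $p\ne0$ annihilates it. We can then write
\[
pf=\sum_a\theta_a(f)\,g_a\qquad(f\in W),
\]
with each $\theta_a$ linear over $R$. Take $f=f_e$ and evaluate at $u=0$. The left side becomes $\sum_vp_vU(e+v)=(\bar pU)(e)$. On the right, the coefficient of $x^v$ in $\theta_a(f_e)$ is $c_{\theta_a}(e-v)$, and $(x^vg_a)(0)=g_a(-v)$. This gives the formula.

If a term is nonzero on $\E_t$, then $v$ is within a bounded distance of $t$ and $v^*$ is bounded. The last statement follows from (F).
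\end{proof}

To show that there are many maps $\theta$, we will use the distribution of the internal coordinates. Let $x^v$ act on measures on $E^s$ as translation by $v^*$.

\begin{lemma} \label{Measures}
There is an $R$-linear map $f\mapsto\nu_f$ from $W$ to the compactly supported signed measures on $E^s$ such that the total masses of $\nu_{f_1},\dots,\nu_{f_m}$ form an eigenvector of $M$ for $\lambda$.
\end{lemma}

\begin{proof}
Let $B_L\subset\R^n$ be the ball of radius $L$ about $0$. For $f\in W$, the measures
\[
\frac1{\vol B_L}\sum_{u\in\Gamma\cap B_L}f(u)\,\delta_{u^*}
\]
have a common compact support, and their total variation is bounded by (F). Since $W$ is countable, there is a sequence $L\to\infty$ along which they converge weakly for all $f$. Let $\nu_f$ be the limit. Translating $B_L$ by a fixed vector changes $O(L^{n-1})$ nonzero terms. So $f\mapsto\nu_f$ is $R$-linear.

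The mass of $\nu_{f_i}$ is the limiting number of tiles of type $i$ in $U$ per unit volume. The vector of masses is nonzero. For arbitrarily large $j$, the set $U$ is partitioned into translates of the patches $\omega^j(T_i)$, so this vector lies in the closed cone $M^j\R^m_{\ge0}$. By the Perron--Frobenius theorem it is an eigenvector for $\lambda$.
\end{proof}

\section{Galois conjugates and ranks} \label{SecGalois}

By a \emph{root} we mean one of the $d$ roots of the minimal polynomial of $A$. Let $H=\Hom(\Gamma,\C)$, which is the space of complex-valued linear forms on $V$. For a root $\beta$ and a set of roots $I$, put
\[
H_\beta=\{\xi\in H \mid \xi\circ A=\beta\xi\},\qquad H_I=\bigoplus_{\beta\in I}H_\beta .
\]
Each $H_\beta$ has dimension $k$. Let $I_u$ and $I_s$ be the sets of roots of modulus greater and less than one, so that $\#I_u/d=n/D$. The forms in $H_{I_u}$ are those that vanish on $E^s$, and we regard them as forms on $\R^n$. The forms in $H_{I_s}$ are those that vanish on $E^u$.

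An element $a\in\C[\Gamma]$ defines the entire function $a(\xi)=\sum_va_ve^{\xi(v)}$ on $H$. For vectors of length $m$ we write $a\cdot b=\sum_ia_ib_i$.

In Section \ref{SecExpansion} we will also need the results of this section for a \emph{quotient} $\Gamma'$ of $\Gamma$. By this we mean a nonzero torsion-free quotient by an $A$-invariant subgroup. We write $R'$, $H'$, $H'_\beta$ and $H'_I$ for the corresponding objects, and regard $H'$ as a subspace of $H$. The case $\Gamma'=\Gamma$ is allowed.

\begin{lemma} \label{Galois}
Let $I$ be a set of roots and $\rho=\lceil\delta\,\#I/d\rceil$. Let $\Phi:H_I\to\C^m$ be an entire function such that $\Phi(0)$ is an eigenvector for $\lambda$ of $M$ or of its transpose. Fix a root $\beta$.
\begin{enumerate}
\item There are formal power series $\Phi^1,\dots,\Phi^\rho$ on $H_\beta$, with values in $\C^m$, whose constant terms are eigenvectors of the same matrix for distinct eigenvalues, and which have the following property. If $\Gamma'$ is a quotient, $a\in R'^m$ and $a\cdot\Phi=0$ on $H'_I$, then $a\cdot\Phi^l=0$ on $H'_\beta$ for all $l$.
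\item For every quotient, $\{a\in R'^m \mid a\cdot\Phi=0\text{ on }H'_I\}$ has rank at most $m-\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
A field automorphism $\sigma$ of $\C$ acts on $H$ by $\xi\mapsto\sigma\circ\xi$. It preserves each $H'$ and takes $H_I$ to $H_{\sigma I}$. If $F$ is a polynomial on $H_I$, then
\[
F^\sigma(\xi)=\sigma\big(F(\sigma^{-1}\circ\xi)\big)
\]
is a polynomial on $H_{\sigma I}$. This operation preserves sums, products and degrees, and it fixes the coordinate functions $\xi\mapsto\xi(v)$. We apply it to each homogeneous term of $\Phi$ and obtain a formal power series $\Phi^\sigma$ on $H_{\sigma I}$. Its constant term is an eigenvector for $\sigma\lambda$.

The homogeneous terms of an element of $R'$ are rational polynomials in the coordinate functions, so they are unchanged. Hence $a\cdot\Phi=0$ on $H'_I$ implies $a\cdot\Phi^\sigma=0$ on $H'_{\sigma I}$.

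Consider the Galois group of a finite Galois extension of $\QQ$ that contains $\lambda$ and the roots. The proportion of its elements $\sigma$ with $\beta\in\sigma I$ is $\#I/d$. The proportion that send $\lambda$ to any one conjugate is $1/\delta$. So there are $\sigma_1,\dots,\sigma_\rho$ such that $\beta\in\sigma_lI$ and the numbers $\sigma_l\lambda$ are distinct. Extend them to automorphisms of $\C$, and let $\Phi^l$ be the restriction of $\Phi^{\sigma_l}$ to $H_\beta$. This proves (1).

No nonzero $v\in\Gamma'$ is annihilated by all of $H'_\beta$, since by conjugation it would be annihilated by all of $H'$. As $\Gamma'$ is countable, some $\zeta\in H'_\beta$ is injective on $\Gamma'$. Distinct exponentials are linearly independent, so $a\mapsto a(z\zeta)$ embeds $\C[\Gamma']$ in $\C[[z]]$. It therefore preserves the ranks of matrices. The image of the module in (2) is annihilated by the $\rho$ vectors $\Phi^l(z\zeta)$. These are independent over $\C((z))$, because their constant terms are independent over $\C$. This proves (2).
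\end{proof}

Formula \eqref{ctheta} also defines a vector $c_\theta\in R'^m$ for each $R$-linear map $\theta:W\to R'$.

\begin{lemma} \label{ManyChains}
Let $W$ be the pattern module of an admissible set, and let $\Gamma'$ be a quotient. The vectors $c_\theta$, $\theta\in\Hom_R(W,R')$, span a submodule of $R'^m$ of rank at least $\delta(D-n)/D$.
\end{lemma}

\begin{proof}
For $f\in W$ and $\xi\in H_{I_s}$, put $\hat f(\xi)=\int e^{\xi(y)}\,d\nu_f(y)$. Then $\widehat{x^vf}(\xi)=e^{\xi(v)}\hat f(\xi)$. So the restrictions of these functions to $H'_{I_s}$ form a finitely generated $R'$-module $W'$, which is a quotient of $W$.

By Lemma \ref{Measures}, we can apply Lemma \ref{Galois} to $(\hat f_1,\dots,\hat f_m)$. It shows that the images of $f_1,\dots,f_m$ span a submodule of $W'$ of rank at least $\delta(D-n)/D$. Choose a maximal independent subset of these images. Over the field of fractions of $R'$, the dual functionals extend to all of $W'$. After clearing denominators they take values in $R'$, and their vectors $c_\theta$ are independent.
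\end{proof}

From now on $\Phi$ denotes the Laplace transform of the prototiles,
\[
\Phi_i(\xi)=\int_{T_i}e^{\xi(t)}\,dt\qquad(\xi\in H_{I_u}).
\]
Its value at $0$ is the vector of volumes. For $c\in R^m$, the function $c\cdot\Phi$ is the Laplace transform of $\sum_ec(e)1_e$. Hence
\[
\ZZ=\{c\in R^m \mid c\cdot\Phi=0\}.
\]

\begin{theorem} \label{RankThm}
We have
\[
\delta-\frac{\delta n}{D}\ \le\ \rank\K\ \le\ \rank\ZZ\ \le\ m-\frac{\delta n}{D}.
\]
If the characteristic polynomial of $M$ is irreducible, then $\K=\ZZ$.
\end{theorem}

\begin{proof}
The upper bound is Lemma \ref{Galois} for $\Phi$. The lower bound is trivial if $D=n$. If $D>n$, it follows from Lemmas \ref{Slices} and \ref{ManyChains} for $U_*$. When $\delta=m$ the two bounds agree, so $\ZZ/\K$ is a torsion module. It is zero by Lemma \ref{TorsionFree}.
\end{proof}

\begin{example}
For the $aab/ab$-solenoid, $m=\delta=D=2$ and $n=1$, so $\K=\ZZ$ has rank one. For the Rauzy tiling, $m=\delta=D=3$ and $n=2$, and the rank is again one. For the Thue--Morse substitution, $m=2$ and $\delta=D=n=1$. There the difference of the two prototiles, placed on the same interval, lies in $\ZZ$ but not in $\K$.
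\end{example}

\section{The structure of the expansion} \label{SecExpansion}

Throughout this section we assume that $\delta=m\ge2$, so that $D>n$ and $d\ge2$. Our goal is to prove that $k=1$. Put $\rho=mn/D$ and $s=m-\rho$. For a quotient $\Gamma'$, let
\[
\ZZ'=\{a\in R'^m \mid a\cdot\Phi=0\text{ on }H'_{I_u}\}.
\]

\begin{lemma} \label{QuotientRank}
The module $\ZZ'$ has rank $s$. In particular, $s$ is an integer with $0<s<m$.
\end{lemma}

\begin{proof}
Lemma \ref{Galois} gives $\rank\ZZ'\le s$. By Lemma \ref{ManyChains}, it remains to show that $c_\theta\in\ZZ'$ when $W$ is the pattern module of $\T$ and $\theta\in\Hom_R(W,R')$.

Fix a nonzero $\xi\in H'_{I_u}$, and let $w(f)$ be the value of $\theta(f)$ at $-\xi$. Then $w(x^vf)=e^{-\xi(v)}w(f)$. The number that we must show to be zero is
\[
J=c_\theta(\xi)\cdot\Phi(\xi)=\sum_iw(f_i)\Phi_i(\xi).
\]
Let $z\in\R^n$ with $|z|\le1$. For almost every $t$, each translate $\T+u$ has exactly one tile containing $t+z$. Hence
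\[
J=\sum_{i,j,v}w(f_{T_i}f_{T_j+v})\int_{T_i\cap(T_j+v-z)}e^{\xi(t)}\,dt ,
\]
and the sum is finite. Now substitute $t=t'+v-z$ and use $f_{T_i}f_{T_j+v}=x^v(f_{T_i-v}f_{T_j})$. This gives
\[
J=e^{-\xi(z)}\sum_{i,j,v}w(f_{T_j}f_{T_i-v})\int_{T_j\cap(T_i-v+z)}e^{\xi(t')}\,dt'=e^{-\xi(z)}J,
\]
where the last equality is the previous formula for $-z$. We can choose $z$ with $e^{-\xi(z)}\ne1$, so $J=0$.
\end{proof}

We regard $\C[\Gamma']$ as the ring of regular functions on the torus $\mathbb{T}=\Hom(\Gamma',\C^\times)$. Then $a(0)$ is the value of $a$ at the identity. Also $a^A=a\circ\alpha$, where $\alpha(\chi)=\chi\circ A$ is a surjective endomorphism of $\mathbb{T}$ with finite kernel.

\begin{lemma} \label{Hypersurface}
Suppose $g,\mu_1,\mu_2\in\C[\Gamma']$ satisfy $g\ne0$, $\mu_1(0)\ne0$ and $\mu_1g^A=\mu_2g$. Then $g(0)\ne0$.
\end{lemma}

\begin{proof}
Suppose $g(0)=0$, and let $Y$ be an irreducible component of $\{g=0\}$ through the identity. Since $\mu_1$ does not vanish identically on $Y$, the function $g\circ\alpha$ does. So $\alpha(Y)$ is again such a component. There are finitely many of them, so one satisfies $\alpha^j(Y)=Y$ for some $j\ge1$.

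Let $g_0$ be an irreducible equation for this $Y$, and let $\Delta$ be its Newton polytope, which is not a point. The preimage of $Y$ under $\alpha^j$ is a union of translates of $Y$. So, up to a unit, $g_0\circ\alpha^j$ is a product of $b\ge1$ translates of $g_0$. Each of these has Newton polytope $\Delta$. Hence $A^j\Delta$ is a translate of $b\Delta$, and $b^{-1}A^j$ permutes the vertices of $\Delta-\Delta$. Some power of $A$ then has a rational eigenvalue. This contradicts Lemma \ref{Normalize}(1), since $d\ge2$.
\end{proof}

Take the exterior product of $s$ independent elements of $\ZZ'$ and divide it by the greatest common divisor of its coordinates. This gives a vector $P'\in\Lambda^s(R'^m)$ with coprime coordinates. They remain coprime over $\C$. Let $\Mn$ be the matrix with entries $\sum_{y\in\Dig_{ij}}x^y$, so that $\Mn(0)=M$. We use the same symbol for its image over $R'$.

\begin{lemma} \label{Pluecker}
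There is $\mu'\in R'$ with $\mu'(0)\ne0$ and $(\Lambda^s\Mn)\,P'^A=\mu'P'$.
\end{lemma}

\begin{proof}
The subdivision of the sets $QT_j$ gives
\[
\big((\Mn a^A)\cdot\Phi\big)(\xi)=\lambda\,(a\cdot\Phi)(\xi\circ A).
\]
So $a\mapsto\Mn a^A$ maps $\ZZ'$ into itself. Hence $(\Lambda^s\Mn)P'^A=\mu'P'$ for some $\mu'$ in the field of fractions, and $\mu'\in R'$ by coprimality.

The coordinates of $P'^A$ are also coprime, because preimages under $\alpha$ preserve codimension. Multiplying by the adjugate of $\Lambda^s\Mn$ now shows that $\mu'$ divides $\det\Lambda^s\Mn$. The value of this determinant at $0$ is a power of $\det M$, which is nonzero by irreducibility.
\end{proof}

\begin{theorem} \label{SimpleThm}
If $m\ge2$ and the characteristic polynomial of $M$ is irreducible, then $k=1$. Thus every power of $Q$ has simple eigenvalues.
\end{theorem}

\begin{proof}
Write $P$ and $\mu$ for the vector and the multiplier that belong to $\Gamma$ itself. Fix a root $\beta$, and let $\Phi^1,\dots,\Phi^\rho$ be the series of Lemma \ref{Galois}. Their constant terms are independent, so the vectors they annihilate form a free direct summand of rank $s$ in $\C[[H_\beta]]^m$. Let $\Psi$ be the exterior product of a basis of this summand. Then $\Psi(0)\ne0$, and $\Psi(0)$ represents an $M$-invariant subspace of $\C^m$ of dimension $s$.

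By Lemmas \ref{Galois} and \ref{QuotientRank}, each $P'$ is proportional to $\Psi$ on $H'_\beta$. One coordinate of $\Psi$ is a unit, so in particular
\[
P=\varphi\Psi\quad\text{on }H_\beta,\qquad\text{with }0\ne\varphi\in\C[[H_\beta]].
\]

We claim that $\varphi(y\eta)\in\C[[y]]$ is nonzero for every nonzero $\eta\in H_\beta$. Let $\Gamma'=\Gamma/\ker\eta$, and let $\pi:\C[\Gamma]\to\C[\Gamma']$ be the projection. The map $a\mapsto a(y\eta)$ embeds $\C[\Gamma']$ in $\C[[y]]$. Choose $\zeta\in H_\beta$ that is injective on $\Gamma$, and let $\partial$ be the derivation of $\C[\Gamma]$ with $\partial x^v=\zeta(v)x^v$. Then
\[
P(y\eta+z\zeta)=\sum_{l\ge0}\frac{z^l}{l!}\,(\pi\partial^lP)(y\eta).
\]
This series is nonzero, as one sees by putting $y=0$. Let $b\ge0$ be least with $\pi\partial^bP\ne0$. The claim is that $b=0$.

Compare the terms of lowest order in $z$ in $P=\varphi\Psi$. We find that $(\pi\partial^bP)(y\eta)$ is proportional to $\Psi(y\eta)$, and hence to $P'(y\eta)$. By the embedding above and coprimality,
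\[
\pi\partial^bP=gP'\qquad\text{for some nonzero } g\in\C[\Gamma'].
\]
Now apply $\pi\partial^b$ to $(\Lambda^s\Mn)P^A=\mu P$. We have $\partial(a^A)=\beta(\partial a)^A$, and $\pi$ kills all derivatives of $P$ and $P^A$ of order less than $b$. With Lemma \ref{Pluecker} this gives
\[
\beta^b\mu'\,g^A=\pi(\mu)\,g .
\]
By Lemma \ref{Hypersurface}, $g(0)\ne0$. So $\beta^b=\mu(0)/\mu'(0)$ is rational. Every positive power of $\beta$ has degree $d\ge2$, so $b=0$. The claim is proved.

Let $o(\eta)$ be the order of vanishing of $\varphi(y\eta)$ at $y=0$. Evaluate $(\Lambda^s\Mn)P^A=\mu P$ at $y\eta$ and take the terms of lowest order in $y$. We obtain
\[
\beta^{o(\eta)}(\Lambda^sM)\Psi(0)=\mu(0)\Psi(0).
\]
Since $\mu(0)\ne0$ and $\beta$ is not a root of unity, $o(\eta)$ is the same for all $\eta\ne0$. In other words, the lowest homogeneous term of $\varphi$ has no zero on $H_\beta\setminus\{0\}$.

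If $k\ge2$, that term must be a constant. Then $\Psi(0)$ is a multiple of the rational vector $P(0)$. So $M$ has a rational invariant subspace of dimension $s$, where $0<s<m$. This contradicts irreducibility.
\end{proof}

\section{Periodicity and the main results} \label{SecMain}

Consider the ideal
\[
\Ann=\{p\in R \mid q_t(p\T)=0\text{ for almost every }t\}.
\]
Explicitly, $q_t(p\T)=\sum_vp_v[\T+v]_t$. The map $\omega_t$ sends $[\T+v]_t$ to $[\T+Qv]_{Qt}$. So $p\in\Ann$ implies $p^A\in\Ann$.

\begin{proposition} \label{NonzeroAnn}
If $\K=\ZZ$, then $\Ann\ne0$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{Decompose} to $U=\T$. By Lemma \ref{Slices}, each term of the sum lies in $\ZZ$, and hence in $\K$. There are countably many terms, and only finitely many of them are nonzero on any $\E_t$. So $q_t(\bar p\T)=0$ almost everywhere.
\end{proof}

The first two paragraphs of the next proof follow \cite{KS}.

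\begin{proposition} \label{Periodic}
If $\Ann\ne0$ and $k=1$, then there is $N\ge1$ such that $[\T+v]_t=[\T]_t$ for all $v\in N\Gamma$ and almost every $t$.
\end{proposition}

\begin{proof}
Take a nonzero $p\in\Ann$ with integer coefficients. Put $b=\sum_v|p_v|$ and $p_{(l)}=\sum_vp_vx^{lv}$. If $l>b$ is prime, then $p_{(l)}\equiv p^l$ modulo $l$. So, for almost every $t$, the coordinates of $q_t(p_{(l)}\T)$ are divisible by $l$. They are at most $b$ in absolute value, so $p_{(l)}\in\Ann$. By induction, $p_{(l)}\in\Ann$ for every $l\ge1$ that is coprime to $b!$.

Let $\chi\in\Hom(\Gamma,\C^\times)$ be a common zero of $\Ann$. Since $\Ann$ is invariant under $A$,
\[
\sum_vp_v\,\chi(A^jv)^{1+l\,b!}=0\qquad\text{for all } j,l\ge0 .
\]
By the Vandermonde determinant, for each $j$ there are distinct $v,v'$ in the support of $p$ with $\chi(b!\,A^j(v-v'))=1$.

Colour $j$ by such a pair. By van der Waerden's theorem, there is a progression $j_0+lj_1$, $0\le l<D$, of a single colour $(v,v')$, where $j_0\ge0$ and $j_1\ge1$ are bounded in terms of $p$ and $D$. Since $k=1$, the characteristic polynomial of $A^{j_1}$ is irreducible. So the $D$ vectors $b!\,A^{j_0+lj_1}(v-v')$ generate a subgroup of finite index in $\Gamma$, and $\chi$ is trivial on it. Only finitely many subgroups arise in this way. Hence there is $N$ such that every common zero of $\Ann$ is trivial on $N\Gamma$.

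Let $v\in N\Gamma$. By the Nullstellensatz, a power of $x^v-1$ lies in $\Ann$. For almost every $t$, each coordinate of $q_t(x^{lv}\T)$ is then a polynomial in $l\in\Z$. It takes only the values $0$ and $1$, so it is constant.
\end{proof}

\begin{theorem} \label{MainThm}
Let $\T$ be a self-affine tiling of $\R^n$ whose expansion is of Pisot type and whose substitution matrix has irreducible characteristic polynomial. Suppose that $m\ge2$, or that $m=1$ and every power of $Q$ has simple eigenvalues. Then $\T$ has pure discrete spectrum.
\end{theorem}

\begin{proof}
The hypotheses survive the passage to a power in Lemma \ref{Normalize}. We have $\K=\ZZ$ by Theorem \ref{RankThm}. We have $k=1$ by Theorem \ref{SimpleThm} if $m\ge2$, and by assumption if $m=1$. So Propositions \ref{NonzeroAnn} and \ref{Periodic} apply. Fix $v\in N\Gamma$.

Consider the overlaps $(e,e')$ with $e\in\T$ and $e'\in\T+Q^jv$ for some $j\ge0$. This family is closed under taking descendants. Its widths are bounded, so it is finite up to translation. Since $Q^jv\in N\Gamma$, the two tiles of each overlap are equivalent at almost every point of their intersection. Hence there is $j_0$ such that, for every overlap in the family, the descendants of level $j_0$ with two equal tiles account for at least half of the measure.

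Two equal tiles have only equal descendants, so iteration gives
\[
1-\dens(Q^jv)\le2^{-\lfloor j/j_0\rfloor}.
\]
The group $N\Gamma$ contains a basis of $\R^n$, and Theorem \ref{Criterion}(1) completes the proof.
\end{proof}

We return to the stable groupoid. Let $\Xi$ be the group generated by the return vectors. Then $Q\Xi\subseteq\Xi$, and $\Xi_\infty=\bigcup_{j\ge0}Q^{-j}\Xi$. When $\delta=m\ge2$, the tiling has no nonzero period by Lemma \ref{Normalize}, so $G^s(\Per)$ is defined.

\begin{theorem} \label{GroupoidThm}
Suppose that $Q$ is of Pisot type, that $m\ge2$, and that the characteristic polynomial of $M$ is irreducible. Then $G^s(\Per)$ is an open subgroupoid of $\R^n\rtimes\Xi_\infty$, and for every $v\in\Xi_\infty$ the set
\[
X_v=\{t \mid (t,t-v)\in G^s(\Per)\}
\]
has full Lebesgue measure. Consequently $C^*(G^s(\Per))$ is a subalgebra of $C_0(\R^n)\rtimes\Xi_\infty$ that is weakly dense in $L^\infty(\R^n)\rtimes\Xi_\infty$.
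\end{theorem}

\begin{proof}
If $(t,t')\in G^s(\Per)$, then some $Q^j(t-t')$ is a return vector. Together with the description of the topology, this gives the first statement.

Let $v$ be a return vector. Then $X_v$ contains the interior of a tile. By \eqref{StableIs} and Proposition \ref{Periodic}, it is invariant under $N\Gamma$ up to null sets. Since $N\Gamma$ is dense, $X_v$ has full measure. The vectors $v$ for which $X_v$ has full measure form a group, and $QX_v=X_{Qv}$. So this group contains $\Xi_\infty$.

The inclusion of an open subgroupoid induces an inclusion of reduced $C^*$-algebras. Let $u_v$ be the unitary that implements translation by $v$. The weak closure of $C^*(G^s(\Per))$ contains $L^\infty(\R^n)$, and it contains $1_{X_v}u_v=u_v$ for every $v\in\Xi_\infty$.
\end{proof}

\begin{example}
For the $aab/ab$-solenoid, $\Xi_\infty=\Z[\tau]$. So the subgroupoids $G_j(\Per)$ of \cite{DY} increase to a subset of full measure in $\R\rtimes\Z[\tau]$. The $C^*$-algebra of this last groupoid is Morita equivalent to the rotation algebra of the golden mean.
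\end{example}

\section{Counterexamples} \label{SecCounter}

We now show that two of the hypotheses of Theorem \ref{IntroMain} are needed. Both examples come from shifting the rows of a product substitution, a device familiar from self-replicating tilings \cite{Ken1}.

\begin{proposition}
Each of the following occurs, up to passing to a power, for a self-affine tiling of $\R^2$ that does not have pure discrete spectrum.
\begin{enumerate}
\item $m=2$, $Q=\operatorname{diag}(1+\sqrt2,3)$, and $M$ has the irreducible characteristic polynomial $X^2-6X-9$.
\item $m=1$ and $Q=\operatorname{diag}(3,3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from a substitution of intervals $J_i$, with left endpoints at $0$, factor $\beta$ and digit sets $\Dig^0_{ij}$ in a ring $L$.
\begin{itemize}
\item For (1), take $\beta=1+\sqrt2$ and the rule $a\mapsto aab$, $b\mapsto a$, with lengths $\beta$ and $1$. Put $L=\Z[\sqrt2]$ and $\gamma=1/\sqrt2$.
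\item For (2), take $\beta=3$ and a single unit interval. Put $L=\Z$ and $\gamma=1/2$.
\end{itemize}
In both cases $\gamma\notin L$, $2\gamma\in L$ and $\beta\gamma-\gamma\in L$.

Let $\epsilon(0)=\epsilon(1)=0$ and $\epsilon(2)=1$. Define $Q=\operatorname{diag}(\beta,3)$ and
\begin{align*}
\Dig_{ij}&=\{(z+\epsilon(y)\gamma,\,y) \mid z\in\Dig^0_{ij},\ y\in\{0,1,2\}\},\\
T_i&=\Big\{\Big(z+\gamma\sum_{l\ge1}\epsilon(y_l)\beta^{-l},\ \sum_{l\ge1}y_l3^{-l}\Big)\ \Big|\ z\in J_i,\ y_l\in\{0,1,2\}\Big\}.
\end{align*}
These sets are compact. At each height that is not a triadic rational, the horizontal slice of $T_i$ is a translate of $J_i$, and the translation is continuous at that height. So $T_i$ is the closure of its interior. The subdivision rule follows by splitting off the digit $y_1$, and the slices show that the pieces have disjoint interiors. The matrix $M$ is three times the matrix of the interval substitution.

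Differences of tile positions in a patch $\omega^j(T_i)$ lie in $(L+\Z\gamma)\times\Z$. In case (1), the Galois conjugates of their first coordinates are bounded independently of $j$. So in both cases these differences lie in a fixed Meyer set. In particular the substitution has finite local complexity, and a power of it fixes a repetitive tiling whose return vectors form a Meyer set.

For an integer $y\ge0$, let $\sigma(y)$ be the number of ternary digits of $y$ that equal $2$. The tiles in row $y$ of a large patch $\omega^N(T_i)$ have horizontal positions in $L+\sigma(y)\gamma$. Choose a return vector $v=(v_1,1)$, and let $c\in\{0,1\}$ satisfy $v_1\in L+c\gamma$. Then $Q^jv\in(L+c\gamma)\times\{3^j\}$. So translation by $Q^jv$ can take a tile in row $y$ to a tile of the patch only if
\[
\sigma(y+3^j)-\sigma(y)\equiv c\pmod 2 .
\]
The left side is $0$ when the digit of $3^j$ in $y$ is $0$, and it is $1$ when that digit is $1$. Hence the congruence fails for at least a third of the rows. It follows that $\dens(Q^jv)\le2/3$ for all $j$. By Theorem \ref{Criterion}(2), the spectrum is not pure discrete.
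\end{proof}

\end{document}
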